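# Competition among Ground States in a Spin Glass Model of the Vertex Cover Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The minimum vertex covers of a random graph of large mean degree $c$ fall into macroscopically separated states. We prove that the number $K$ of these states stays finite as the graph grows and converges in law to a logarithmic series distribution. We also obtain the joint law of the numbers of low excited states. There is no long range frustration inside a state. It comes entirely from ties between states, and the probability of having no tie is asymptotic to $1/\ln c$ for large $c$. The fraction of frozen vertices is not self-averaging: in the limit it is an explicit function of $K$.

---

A spin glass with integer energies can have several macroscopic states of exactly the same lowest energy. The zero temperature cavity method [2] weights states with a parameter $y$ and predicts the energy density. Other properties of the ground states depend on how many states tie in the sample at hand. One example is the set of spins that are frozen in all of them.

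For the vertex cover problem, Zhou [1] proposed that distant unfrozen vertices of a single state frustrate each other once the mean degree exceeds $e$. His mean field theory, corrected in an erratum and extended in [3], describes this by an order parameter $R>0$. He left the competition among states open, and conjectured a deterministic formula for the fraction of vertices frozen in all states.

Rigorous work has dealt mainly with the energy and with coarse geometry. On Erdős–Rényi graphs the ground-state energy density exists [4], its large-degree asymptotics are known [5], and near-optimal configurations form separated clusters [6]. On random $d$-regular graphs the one-step replica symmetry breaking (1RSB) energy is exact for large $d$ [7], and in fact for $d\ge20$ [8]. The Mézard–Parisi formula is now proved for a class of diluted models [9]. In regular NAE-SAT, boundedly many clusters carry most solutions in the condensed phase [10]. Closest to our question, Chen and Guo [11] bound the number of ground-state clusters by a polynomial in the graph size $N$ when the mean degree is a small power of $N$. To our knowledge, neither tightness of this number nor a limit law for it, or for the frozen fraction, was known at large fixed mean degree.

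Here we solve the competition among states for all sufficiently large $c$. No cavity ansatz is assumed and the Hamiltonian is not perturbed.

We begin with the model. In $G=G(N,c)$ each pair of the $N$ vertices is an edge with probability $c/N$. (Using $c/(N-1)$ changes the law by $o(1)$ in total variation.) A *configuration* is the set $I$ of uncovered vertices of a vertex cover, that is, an independent set. Let $\alpha(G)$ be the largest size of a configuration and let $L=\ln c$. By [4,5], $\alpha(G)/N$ converges in probability to a constant $\rho=1-X_{\min}$, and

$$c\rho=2\,(L-\ln L-\ln2+1)+o_c(1),\tag{1}$$

where $o_c(1)\to0$ as $c\to\infty$.

Call $I$ *large* if $|I|\ge(1-1/L)\rho N$. Two large configurations belong to the same *state* if they share more than $\rho N/2$ vertices. With high probability (whp) this is an equivalence relation (Lemma 1). Single spin flips then cannot lead from one state to another without crossing a barrier of order $N$.

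The *height* $h(C)$ of a state $C$ is the largest size of its configurations, and its *gap* is $\alpha(G)-h(C)$. Its configurations of size $h(C)$ are *optimal*. A vertex is positively frozen, negatively frozen or unfrozen in $C$ if it lies in all, none, or some but not all of them. We write $B_C$ for the positively frozen set, $K_j$ for the number of states of gap $j$, and $K=K_0$.

Three further quantities refer to all minimum covers together. The fractions of vertices that are always uncovered and always covered are $q_+$ and $q_-$. The fraction of *frustrated pairs* is $F$: each vertex of such a pair is covered in some minimum cover, but no minimum cover contains both.

The answer is expressed through a number $a=e^y>1$ and a law $\mu$ on $[0,1]$. Put $\theta=1-1/a$. Let $p_1,p_2,\dots$ be independent with law $\mu$, let $d$ be an independent Poisson($c$) variable, and set

$$P=\prod_{i\le d}(1-p_i),\qquad P_1=\sum_{i\le d}p_i\prod_{j\le d,\,j\ne i}(1-p_j),$$

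$$p=\frac{aP}{1+(a-1)P},\qquad p_-=\frac{1-P-P_1}{1+(a-1)P}.$$

With $\tilde p$ an independent copy of $p$, consider the conditions

$$p\text{ has law }\mu,\tag{2}$$

$$\rho=\mathbb Ep+\frac c2\,\mathbb E\,\psi_a(p\tilde p),\qquad \psi_a(x)=\frac{x}{x+a(1-x)}.\tag{3}$$

Equation (2) is the survey propagation equation [2,12]. Throughout, $\varepsilon=10^{-3}$.

**Theorem.** *There is $c_0$ such that the following holds for each fixed $c\ge c_0$. Equations (2) and (3) have exactly one solution with*

$$1<a\le c^{5/4},\qquad(1-3\varepsilon)\rho\le\mathbb Ep\le\rho,\qquad\mathbb Ep^2\le\varepsilon\rho,\tag{4}$$

*and it satisfies $a=(1+o_c(1))\,e^2c/(2\ln c)$. As $N\to\infty$:*

*(i) Fix $k,m$ and choose $m$ vertices uniformly at random. Whp, in every state of gap at most $k$, all spin assignments to the chosen vertices that are unfrozen in that state occur among its optimal configurations.*

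*(ii) For integers $k_0\ge1$ and $k_1,\dots,k_r\ge0$ with sum $s$,*

$$\mathbb P(K_0=k_0,\dots,K_r=k_r)\to\frac{(s-1)!}{y}\prod_{j=0}^r\frac{(\theta a^{j-r})^{k_j}}{k_j!}.\tag{5}$$

*In particular,*

$$\mathbb P(K=k)\to\frac{(1-e^{-y})^k}{k\,y},\qquad k\ge1.\tag{6}$$

*(iii) Up to errors that vanish in probability,*

$$q_+=\mathbb Ep^K,\qquad q_-=\mathbb Ep_-^K,\qquad F=\mathbb E(p+\tilde p-p\tilde p)^K-2\,\mathbb Ep^K+(\mathbb Ep^K)^2,\tag{7}$$

*where the expectations are taken with $K$ held fixed.*

*(iv) The same pair $(a,\mu)$ satisfies*

$$y\rho=\mathbb E\ln\bigl(1+(a-1)P\bigr)-\frac c2\,\mathbb E\ln(1-\theta p\tilde p).\tag{8}$$

Part (iv) is a by-product that identifies $y$. The right side of (3) is the partial $y$-derivative of the right side of (8). The two equations together are therefore the 1RSB condition of zero complexity, $\Sigma(y)=0$ [2].

Part (i) shows that the order parameter $R$ of [1] vanishes in each state at large $c$, whereas the mean field equations make it positive. Long range frustration nevertheless exists. By (4), $\mu$ gives positive mass to $(0,1)$, so the expression for $F$ in (7) is zero for $K=1$ and positive for every $K\ge2$. A sample is thus free of it with limiting probability

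$$\frac{1-e^{-y}}{y}=\frac{1+o_c(1)}{\ln c}.$$

By (6), $\ln K/\ln c$ becomes uniform on $[0,1]$ when $c\to\infty$ after $N\to\infty$.

Part (iii) replaces the conjectured formula for the frozen fraction $\Gamma=q_++q_-$. Its limit $\mathbb Ep^K+\mathbb Ep_-^K$ decreases strictly with $K$, so no deterministic formula can hold. The conjecture of [1] that a vertex positively frozen in one state is so in all states also fails, because distinct sets $B_C$ are nearly disjoint.

The proof, given in the appendix, rests on the fact that adding one vertex of any prescribed degree hardly changes the law of $G$. This is an exact form of stochastic stability [13]. Vertices of very high degree raise different states independently, and invariance under such raising forces Poisson statistics.

Several steps adapt earlier ideas. Lemma 7 is a marked lattice version of the theorem of Ruzmaikina and Aizenman, and follows their strategy; Arguin and Aizenman also used independent increments to obtain exchangeable marks [14]. Lemma 1 uses the overlap gap of [6] and frozen cores as in [7,11]. The counting device in Lemma 2 appears in [11] for growing degree. Part (iv) uses the Aizenman–Sims–Starr scheme [13]. Ties of the kind in (6) are familiar for independent discrete variables [15] and in the discrete random energy model [16]. There the probabilities oscillate with the system size, while here they converge.

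In summary, at large mean degree each state is free of long range frustration, the states tie according to (5), and the number of ties determines the frozen and frustrated fractions. The constant $c_0$ is not explicit, and we make no claim for $e<c<c_0$, where numerical work suggests a richer structure [17].

## Appendix: Proof of the theorem

We take $c$ large and fixed. By (1), $e^{c\rho}=c^{2+o_c(1)}$ and $\rho=c^{-1+o_c(1)}$. We write $\partial S$ for the set of neighbours of $S$, and $M_k=K_0+\dots+K_k$.

**States and cores.** Keep $N$ as the reference size. A graph on $N+O(1)$ vertices is *good* if $\alpha\le(1+1/L)\rho N$ and, for all large $I,J$:

(a) $|I\cap J|\le\varepsilon\rho N$ or $|I\setminus J|\le\varepsilon\rho N$;

(b) $|\partial S\cap I|>2|S|$ whenever $S\cap I=\emptyset$ and $\varepsilon\rho N\le|S|\le3\varepsilon\rho N$.

Induced subgraphs of good graphs are good.

**Lemma 1.** *A random graph on $N+O(1)$ vertices with edge probability $c/N$ is good whp. In a good graph the states are the classes of the equivalence relation $|I\cap J|>\varepsilon\rho N$. Each state $C$ has a core $Q$, with $|Q|\ge(1-3\varepsilon)\rho N$, such that*

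$$|Q\setminus J|\le2\,(h(C)-|J|)\qquad\text{for all }J\in C.\tag{9}$$

*Proof.* We measure exponents in units of $N\rho L$, up to $o_c(1)$. Pairs with $|I\cap J|=t\rho N$ number $\exp(2-t)$, and each is a pair of independent sets with probability $\exp(-2+t^2)$. The total exponent $-t(1-t)$ is negative when $t$ stays away from $0$ and $1$. This gives (a).

If (b) fails with $|S|=x\rho N$, then $S$ has no edge to $I\setminus T$ for some $T\subset I$ with $|T|\le2|S|$. The triples $(I,S,T)$ have exponent $1+x$, and their probability has exponent $-1-2x(1-2x)$. The sum $-x(1-4x)$ is negative, which gives (b).

By (a), $|I\cap J|>\varepsilon\rho N$ forces $|I\setminus J|,|J\setminus I|\le\varepsilon\rho N$. The relation is therefore transitive and agrees with our definition of states.

Take an optimal $I\in C$. Let $S_0$ maximize $2|S|-|\partial S\cap I|$ among sets disjoint from $I$ of size at most $3\varepsilon\rho N$. The maximum is nonnegative, so (b) gives $|S_0|<\varepsilon\rho N$. Hence $Q=I\setminus\partial S_0$ has the stated size.

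For $J\in C$, the set $S=J\cap\partial Q\subset J\setminus I$ is disjoint from $S_0$ and has size at most $\varepsilon\rho N$. Comparing $S_0\cup S$ with $S_0$ gives $2|S|\le|\partial S\cap Q|\le|Q\setminus J|$. So $(J\setminus S)\cup Q$ is a configuration of $C$ of size at least $|J|+|Q\setminus J|/2$. ∎

In particular $Q\subset B_C$. We will often use the following consequence of the lemma.

(★) If $I,J\in C$, an independent set containing $I\cap J$ has size at most $h(C)$, and it is optimal in $C$ if equality holds.

Suppose two good graphs with independence number $(\rho+o(1))N$ differ by boundedly many vertices or edges. Their states of bounded gap correspond through shared configurations, and we give corresponding states the same name.

**Lemma 2.** *For $k\ge100$, $\limsup_N\mathbb P(M_k\ge c^{5k/4})\le2^{-k}$.*

*Proof.* Put $m=\lfloor c^{0.9}\rfloor$ and $j=\lceil1.1k\rceil\le1.11k$. Form $G^+$ by adding $j$ blocks of $m$ new vertices, with edge probability $c/N$. Whp no two new vertices are adjacent.

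Suppose $G$ is good, $\alpha(G)=(\rho+o(1))N$ and $M_k\ge c^{5k/4}$. Choose optimal configurations $I_1,\dots,I_n$ from $n=\lceil c^{5k/4}\rceil$ states of gap at most $k$. We omit terms that vanish as $N\to\infty$. A new vertex has no neighbour in $I_i$ with probability $\zeta=e^{-c\rho}$. For $i\ne i'$, it has none in $I_i\cup I_{i'}$ with probability at most $\kappa\zeta^2$, where $\kappa=e^{\varepsilon c\rho}$.

Let $E_i$ be the event that every block has a vertex with no neighbour in $I_i$. With $\omega=1-(1-\zeta)^m\ge m\zeta/2$,

$$\mathbb P(E_i)=\omega^j,\qquad\mathbb P(E_i\cap E_{i'})\le(m^2\kappa\zeta^2)^j\le(4\kappa\omega^2)^j.$$

Since $\omega=c^{-1.1+o_c(1)}$, we have $n\omega^j\ge1$. By the second moment inequality, some $E_i$ occurs with probability at least $1/(1+(4\kappa)^j)$.

In that case $\alpha(G^+)\ge\alpha(G)+j-k$, so every maximum independent set of $G^+$ contains at least $j-k$ new vertices. A uniformly chosen maximum independent set is, given its size, a uniform subset of the vertices. This event therefore has probability at most $\binom{jm}{j-k}(2\rho)^{j-k}$. Hence

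$$\limsup_N\mathbb P(M_k\ge c^{5k/4})\le\bigl(1+(4\kappa)^j\bigr)(22e\,m\rho)^{j-k}\le c^{-0.007k}.\qquad∎$$

**No frustration inside a state.** Below, components of $I\triangle J$ are those of the induced subgraph. If $T$ is a union of components, then $I\triangle T$ and $J\triangle T$ are independent sets with total size $|I|+|J|$.

**Lemma 3.** *Fix $k$ and a vertex $v$. Consider the event that a path of $2\ell$ vertices starting at $v$ lies in $I\triangle J$, for some $I,J$ in one state with $|I|,|J|\ge\alpha(G)-k$. Its probability tends to zero as $N\to\infty$ and then $\ell\to\infty$.*

*Proof.* Take $\ell\ge\max(k,100)$. We may assume that $G$ is good and that $M_{k+\ell}<D_\ell:=c^{5(k+\ell)/4}$.

Such a path $\gamma$ has exactly $\ell$ vertices in each of $I$ and $J$. So $I\setminus\gamma$ and $J\setminus\gamma$ lie in one state of $G-\gamma$, whose height is between $\alpha(G)-k-\ell$ and $\alpha(G)$. This state is among the first $D_\ell$ states of $G-\gamma$ in order of decreasing height. Let $Q$ be its core. We fix the ordering and the cores by a rule depending only on $G-\gamma$.

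Every neighbour of $\gamma$ in $Q$ is missing from $I$ or from $J$. By (9), $|\partial\gamma\cap Q|\le4(k+\ell)\le8\ell$.

Now fix the vertex sequence $\gamma$ and condition on $G-\gamma$. For each of the first $D_\ell$ cores, $X=|\partial\gamma\cap Q|$ is binomial with mean at least $2\ell(1-3\varepsilon)c\rho-o(1)$, independently of the edges inside $\gamma$. Thus

$$\mathbb P(X\le8\ell)\le\varepsilon^{-8\ell}\,\mathbb E\,\varepsilon^X\le c^{-3.9\ell}.$$

The expected number of paths from $v$ is at most $c^{2\ell}$. A union bound gives $c^{2\ell}D_\ell\,c^{-3.9\ell}=c^{1.25k-0.65\ell}\to0$. ∎

**Lemma 4.** *Part (i) holds. Moreover, let $A$ be a uniform set of $m$ vertices. Whp, for all states $C$ of gap at most $k$ and all $A'\subset A$,*

$$h_{G-A'}(C)=h_G(C)-|A'\cap B_C|.\tag{10}$$

*Proof.* Apply Lemma 3 with $k+m$. Outside an event of arbitrarily small probability, every component considered below that contains some $v\in A$ lies within a fixed distance of $v$. Whp the corresponding balls are disjoint, nonadjacent and of size $o(N)$.

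Fix an optimal $I\in C$. For each unfrozen $v\in A$ whose spin is to be changed, choose an optimal $J_v$ with the other spin. Let $T_v$ be the component of $v$ in $I\triangle J_v$. By (★), $|I\triangle T_v|=h(C)$. These flips can be made simultaneously, which proves (i). Covering all unfrozen vertices of $A$ gives "$\ge$" in (10).

Conversely, let $J$ be optimal for $C$ in $G-A'$. For $v\in A'\cap B_C$, let $T_v$ be the component of $v$ in $I\triangle J$. The set $I\triangle T_v$ omits $v$, so (★) gives $|I\triangle T_v|\le h(C)-1$. Flipping $T_v$ in $J$ therefore gains at least one vertex. Flipping all of them gives $|J|+|A'\cap B_C|\le h(C)$. ∎

Call an edge $uv$ an *exchange edge* of $C$ if $J\cup\{u\}$ and $J\cup\{v\}$ are both optimal in $C$ for some $J$ avoiding $u,v$. If $G-uv$ is good, this says exactly that deleting the edge raises $h(C)$.

**Lemma 5.** *Uniformly over states of gap zero, the number of exchange edges is $\alpha(G)-|B_C|+o(N)$ in probability.*

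*Proof.* Call $v$ *tame* if its ball of radius $2\ell$ is a tree and the event of Lemma 3 with $k=0$ fails at $v$. Fix an optimal $I\in C$ and a tame $v$. We prove three claims.

*If $uv$ is an exchange edge, every optimal $I'$ contains exactly one of $u,v$.* Suppose $I'$ contains neither. The set $J^+=J\cup\{u,v\}$ is independent in $G-uv$ and has size $h(C)+1$. So some component $T$ of $I'\triangle J^+$ in $G-uv$ has more vertices in $J^+$ than in $I'$. If $T$ contained both $u$ and $v$, a path in $T$ from $v$ to $u$ would, without its last vertex, lie in $I'\triangle(J\cup\{v\})$. It would then have at most $2\ell$ vertices and close a short cycle with $uv$. Hence $I'\triangle T$ is independent in $G$, contradicting (★).

*The vertex $v$ lies in at most one exchange edge.* If $u'v$ were a second one, the optimal set $J\cup\{u\}$ would contain neither $v$ nor $u'$.

*If $v\in I\setminus B_C$, it lies in an exchange edge.* Take an optimal $I'$ omitting $v$. The component $T$ of $v$ in $I\triangle I'$ is a tree with no edge to $I\setminus T$. By (★), its independence number is $|T\cap I|=|T|/2$. By König's theorem it has a perfect matching, which is unique in a tree. Let $uv$ be the matching edge at $v$. The forest obtained by deleting this edge has no perfect matching. It therefore has an independent set of size $|T|/2+1$, which must contain $u$ and $v$. Adding $I\setminus T$ shows that $uv$ is an exchange edge.

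Endpoints of exchange edges are not in $B_C$. So exchange edges are in bijection with $I\setminus B_C$, up to an error bounded by the number of non-tame vertices plus twice the number of edges meeting them. By Lemma 3 and the bounded second moment of the degree, the expected error divided by $N$ vanishes as $N\to\infty$ and then $\ell\to\infty$. ∎

**The limit process and its invariance.** Draw independent uniform vertices $v_1,v_2,\dots$. Give each state the *mark* $\tau^C=(\mathbf 1\{v_j\in B_C\})_j$ in the compact space $E=\{0,1\}^{\mathbb N}$, and put

$$\Pi_N=\sum_C\delta_{(h(C)-\alpha(G),\,\tau^C)}.$$

The first coordinate of a point is its *level*. By Lemma 2 these point processes are tight in the vague topology. Let $\Pi$ be any subsequential limit. Its top level is $0$, and Borel–Cantelli gives

$$\limsup_kM_k^{1/k}\le c^{5/4}\quad\text{a.s.}\tag{11}$$

List the points by decreasing level, breaking ties at random. The vectors $(\tau^i_j)_i$, $j=1,2,\dots$, are exchangeable jointly with the levels. By de Finetti's theorem they are i.i.d. given the levels and their directing measure. In particular the overlaps

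$$W(\tau,\tau')=\lim_m\frac1m\sum_{j\le m}\tau_j\tau'_j$$

exist. By Lemma 1, each *density* $W(\tau,\tau)$ lies in $[(1-3\varepsilon)\rho,\rho]$, and distinct points have overlap at most $\varepsilon\rho$.

Now add finitely many vertices $w$ with random neighbourhoods $A_w$ in $G$. Maximize over the subset of new vertices left uncovered and apply (10). Whp each state of bounded gap rises by

$$\sum_wY_w,\qquad Y_w=\mathbf 1\{A_w\cap B_C=\emptyset\}.$$

Applying (10) with sample vertices also deleted shows that their marks do not change. The vertex $w$ is positively frozen iff $Y_w=1$, and negatively frozen iff $|A_w\cap B_C|\ge2$. Similarly, a new random edge lowers $h(C)$ iff both its ends lie in $B_C$, and it leaves the marks unchanged.

Define the *move of degree $d$* on $\Pi$ as follows. Raise each point by $Y=\prod_{j\le d}(1-\tau_j)$, discard these $d$ coordinates, and shift the top level back to $0$. This map is continuous, and it preserves the law of $\Pi$.

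To see this, add a vertex of degree $d$ to $G$ and relabel at random. Relative to the random graph on $N+1$ vertices with edge probability $c/N$, the result has density equal to the number of degree-$d$ vertices divided by its mean. This density tends to $1$ in $L^1$. So all values of $d$ give the same limit process, and $d=0$ gives $\Pi$.

We also use *recorded moves*. Take $r$ disjoint blocks of coordinates with independent Poisson($c$) sizes, raise each point by $Y_1+\dots+Y_r$, and replace the blocks by the new coordinates $Y_1,\dots,Y_r$. This describes the random graph on $N+r$ vertices with the last $r$ vertices sampled first. It too preserves the law of $\Pi$.

**Lemma 6.** *Almost surely all points of $\Pi$ have the same density $b$, and there are infinitely many points. For each $t>0$, the law of $\Pi$ is invariant under the operation $U_t$ that raises the points by independent Poisson($t$) amounts, keeps their marks, and shifts the top to $0$.*

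*Proof.* Moves do not change densities. Given the levels and the directing measure, successive moves of degree $d$ raise a point of density $x$ independently, each with probability $(1-x)^d$.

Fix rationals $0<\beta<\beta'<1$, make $\lfloor(1-\beta)^{-d}\rfloor$ moves, and let $d\to\infty$. A point of density below $\beta$ rises by an amount that tends to infinity in probability. A point of density at least $\beta'$ rises by $r$ or more with probability at most $\eta^r/r!$, where $\eta=((1-\beta')/(1-\beta))^d\to0$. By (11), whp none of the latter points gets above the original level $0$.

So the following event has probability tending to zero: some point has density below $\beta$, while a point within $k$ levels of the top has density at least $\beta'$. By invariance its probability is zero. Hence all densities are equal to some $b$. Since moves preserve $b$, invariance also holds conditionally on $b$.

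Next make $\lfloor t(1-b)^{-d}\rfloor$ moves. One move raises two given points together with probability at most $(1-2b+\varepsilon\rho)^d=o((1-b)^d)$. The rises of finitely many points thus converge to independent Poisson($t$) variables, independent of the remaining coordinates. Each rise exceeds $r-1$ with probability at most $t^r/r!$, so (11) makes the deep points negligible uniformly in $d$. This proves invariance under $U_t$.

A finite system of two or more points spreads out under $U_t$, so such systems have probability zero. On the invariant event that there is just one point, a recorded move shows that $b$ and $e^{-cb}$ have equal expectations. But $b>e^{-cb}$ throughout the allowed range of $b$. This event is therefore null too. ∎

**Poisson statistics.** For a finite nonzero measure $\nu$ on $(1,\infty)\times E$ with bounded support, let $\mathrm{PP}(\nu)$ be the Poisson process on $\mathbb Z\times E$ in which the marks at levels $\ge j$ have intensity $\int a^{-j}\nu(da,\cdot)$. We view it from its top level. For $a>1$ and a law $\pi$ on $E$, let $\mathcal P(a,\pi)$ be the law of $\mathrm{PP}(a^U\delta_a\otimes\pi)$ with $U$ uniform on $[0,1]$.

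**Lemma 7.** *The law of $\Pi$ is a mixture of laws $\mathcal P(a,\pi)$ with $1<a\le D:=c^{5/4}$.*

*Proof.* Condition on $\Pi$, with points $(-g_i,\tau^i)$, and let $X$ be Poisson($t$). Let $x_t$ be the largest integer $x$ with $\sum_i\mathbb P(X\ge x+g_i)\ge1$, and put $m_i=x_t+g_i$. Since $\Pi$ is infinite, $(x_t-t)/\sqrt t\to\infty$. Thus $\max_i\mathbb P(X\ge m_i+j)\to0$ for each fixed $j$.

By (11), only $O((2D)^m)$ of the $m_i$ equal $m$. Also $\mathbb P(X\ge m)\le(et/m)^m$. So the terms with $m_i>6Dt$ contribute $o(1)$ to $\sum_i\mathbb P(X\ge m_i+j)$. Uniformly for $t\le m\le6Dt$,

$$\frac{\mathbb P(X\ge m+j)}{\mathbb P(X\ge m)}=(m/t)^{-j}+o(1).$$

Indeed, $\mathbb P(X\ge m+1)=\mathbb E[t/(X+1);X\ge m]$, and by log-concavity the overshoot of $X$ above $m$ is $O(\sqrt t)$ in probability.

By the choice of $x_t$, the measure

$$\nu_t=\sum_{i:\,m_i\le6Dt}\mathbb P(X\ge m_i)\,\delta_{(m_i/t,\,\tau^i)}$$

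on $[1,6D]\times E$ therefore has mass between $1-o(1)$ and $6D+o(1)$. Let $\nu$ be a subsequential limit in law, with mass $|\nu|$. By the Poisson limit theorem, the marks of the points that end at levels $\ge x_t+j$ converge, jointly in $j$, to Poisson processes with intensities $\int a^{-j}\nu(da,\cdot)$.

We claim that $\nu$ has no mass at $a=1$. Consider the event that exactly one point ends at a level $\ge x_t$, and that this level is at least $x_t+j$. Its limiting probability is $\mathbb E\,e^{-|\nu|}\int a^{-j}d\nu$. By invariance, this is at most the probability that the two highest points of $\Pi$ are more than $j$ apart. Letting $j\to\infty$ proves the claim. Hence $\Pi$ is a mixture of processes $\mathrm{PP}(\nu)$.

The operation $U_s$ replaces $\nu$ by $e^{s(a-1)}\nu$, and multiplying $\nu$ by an integer power of $a$ only shifts the levels. Choose the real number $x(s)$ so that $a^{-x(s)}e^{s(a-1)}\nu$ has mass one. Let $a_*$ be the largest value of $a$ in the support of $\nu$. The function $(a-1)/\ln a$ is strictly increasing, and

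$$\liminf_{s\to\infty}\frac{x(s)}s\ge\frac{a_*-1}{\ln a_*},$$

since otherwise the mass near $a_*$ would diverge. By dominated convergence the normalized measures concentrate at $a=a_*$. Shift by $\lfloor x(s)\rfloor$ and take a subsequential limit in law. This shows that $\Pi$ is a mixture of processes $\mathrm{PP}(A\,\delta_a\otimes\pi)$ with $a>1$ and $A>0$.

Finally apply $U_s$ with $s$ uniform on $[0,S]$, and let $S\to\infty$. The amplitude becomes $Ae^{s(a-1)}$, so $\log_aA$ modulo $1$ becomes uniform and independent of $(a,\pi)$. Since $M_k^{1/k}\to a$, (11) gives $a\le D$. ∎

The pair $(a,\pi)$ is a measurable function of $\Pi$, by the law of large numbers. Given it, the marks are i.i.d. with law $\pi$ and independent of the levels. The Poisson mapping theorem gives the following rule, in which the uniform phase $U$ absorbs the normalizing constant.

(T) Raising each point of $\mathcal P(a,\pi)$ by a bounded integer function $f(\tau)$ produces $\mathcal P(a,\pi')$ with $\pi'\propto a^f\pi$.

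**The cavity equations.**

**Lemma 8.** *Almost surely $\pi=\bigotimes_j\mathrm{Bernoulli}(p_j)$. Given $a$ and a random law $\mu$, the $p_j$ are i.i.d. with law $\mu$. The pair $(a,\mu)$ satisfies (2)–(4) almost surely.*

*Proof.* Make a recorded move with $r=2$. The covariance of two binary variables is the determinant of their $2\times2$ table of probabilities. The weight $a^{Y_1+Y_2}$ multiplies this determinant by $a^2/Z^2$, where the normalization satisfies $Z\ge1$. Invariance and (T) therefore give

$$\mathbb E\,\mathrm{Cov}_\pi(\tau_1,\tau_2)^2\le c^5\,\mathbb E\,\mathrm{Cov}_\pi(Y_1,Y_2)^2.\tag{12}$$

For a kernel $V\in L^2(\pi\otimes\pi)$, let $V^\circ$ be $V$ centred in both variables. For four independent marks,

$$\|V^\circ\|^2=\tfrac14\bigl\langle(V_{13}-V_{14}-V_{23}+V_{24})^2\bigr\rangle.$$

Write each squared covariance in (12) with four independent marks and average over the conditionally i.i.d. coordinates. The product $\tau_1\tau_1'$ averages to $W(\tau,\tau')$, and $Y_1(\tau)Y_1(\tau')$ averages to $e^{-2cb+cW(\tau,\tau')}$. So (12) becomes

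$$\mathbb E\|W^\circ\|^2\le c^5\,\mathbb E\,e^{-4cb}\|(e^{cW})^\circ\|^2.\tag{13}$$

Decompose $W=\bar w+g(\tau)+g(\tau')+W^\circ$ with $g$ centred. All of $W$, $\bar w$ and $\bar w+g$ take values in $[0,\varepsilon\rho]$. The kernel $W$ is positive semidefinite, so

$$\|g\|^4=\langle g,W1\rangle^2\le\langle g,Wg\rangle\langle1,W1\rangle\le\bar w\,\|W^\circ\|\,\|g\|^2.$$

Thus $\|g\|^2\le\varepsilon\rho\|W^\circ\|$.

The kernel $e^{cW}$ differs from $e^{c\bar w}e^{cg(\tau)}e^{cg(\tau')}$ by at most $c\,e^{2\varepsilon c\rho}|W^\circ|$. After centring, this product kernel has norm $e^{c\bar w}\mathrm{Var}(e^{cg})\le c^2e^{2\varepsilon c\rho}\|g\|^2$. Hence

$$e^{-2cb}\|(e^{cW})^\circ\|\le c(1+\varepsilon c\rho)\,e^{-2(1-4\varepsilon)c\rho}\|W^\circ\|\le c^{-2.9}\|W^\circ\|.$$

With (13) this forces $W^\circ=0$. So the coordinates are pairwise uncorrelated under $\pi$.

For a function $f$ of the first $m$ coordinates, Bessel's inequality now gives $\sum_{j>m}\mathrm{Cov}_\pi(f,\tau_j)^2\le\mathrm{Var}_\pi f$. The terms are identically distributed, so they vanish. Thus $\pi$ is a product measure. Its parameters $p_j$ are exchangeable jointly with $a$, and de Finetti's theorem provides $\mu$. The first two moments of $\mu$ are $b$ and the overlap of two distinct points, which gives (4).

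By (T), a recorded move with $r=1$ preserves $(a,\mu)$ and creates a coordinate with parameter $aP/(1+(a-1)P)$. Invariance gives (2).

For (3), choose a state of gap zero uniformly and let $e_N$ be its number of exchange edges divided by $N$. Let $\Phi$ be bounded and continuous. By symmetry of the edges,

$$\mathbb E[e_N\Phi(\Pi_N)]=\frac c2\,\mathbb E\bigl[\mathbf 1\{uv\text{ is an exchange edge}\}\,\Phi(\Pi_N)\bigr]+o(1),$$

where the right side is evaluated in $G+uv$ for a random pair $u,v$. The new edge is an exchange edge exactly for the states that it lowers. Apply (T) with $f=-\tau_1\tau_2$. Under the tilted law, $\tau_1\tau_2=1$ has probability $\psi_a(p_1p_2)$, independently of the other coordinates. The right side therefore converges to

$$\mathbb E\Bigl[\Phi(\Pi)\,\frac c2\iint\psi_a(xx')\,\mu(dx)\,\mu(dx')\Bigr].$$

By Lemma 5 the left side converges to $\mathbb E[\Phi(\Pi)(\rho-b)]$. Since $\Phi$ is arbitrary, (3) holds almost surely. ∎

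**Lemma 9.** *Equations (2)–(4) have at most one solution, and it satisfies $a=(1+o_c(1))\rho e^{c\rho}$.*

*Proof.* Here $O(\cdot)$ and $o(\cdot)$ refer to $c\to\infty$, and $\|\cdot\|$ is the $L^2$ norm. Put

$$m=\mathbb Ep,\quad s=\mathbb Ep^2,\quad u=aP,\quad\lambda=\mathbb Eu=ae^{-cm},\quad Z=u/\lambda.$$

Then $p=f_\theta(u):=u/(1+\theta u)$ and $u-u^2\le p\le u$. The Poisson generating function gives $\mathbb EZ^k\le e^{csk(k-1)/2}$, with equality for $k=2$.

By (4), $\lambda\le c^{-0.74}$. So $s\le\lambda^2e^{\varepsilon c\rho}\le c^{-1.4}$, and $\mathbb EZ^k=1+o(1)$ for fixed $k\ge1$. It follows that

$$\lambda=(1+o(1))m,\qquad a=\lambda e^{cm}\ge c^{0.99},\qquad\mathbb Eu^4=O(\rho^4).$$

Using $\rho\le c^{-0.99}$, we get

$$\mathbb E\psi_a(p\tilde p)\le2\rho^2/a+\mathbb P(\tilde p>1/2)=O(c^{-2.97}).\tag{14}$$

Now (3) gives $c(\rho-m)=o(1)$, which proves the formula for $a$.

Let primes denote a second solution. Couple $\mu$ and $\mu'$ so as to minimize $\delta=\|p_1-p_1'\|$. Build $u,u'$ from the same Poisson number of such pairs. Put $\Delta=\delta+|\lambda-\lambda'|$. Since $|m-m'|\le\delta$ and $\lambda,\lambda'\ge1/c$,

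$$|\ln a-\ln a'|=O(c\Delta),\qquad|\theta-\theta'|=O(c^{0.01}\Delta).$$

We have $\psi_a'(x)\le4/a$ for $x\le1/2$, and $\psi_a'(x)\le a$ for all $x\in[0,1]$. Also $|\partial\psi_a/\partial\ln a|\le\psi_a$, and (14) holds for every value between $a$ and $a'$. Subtracting the two copies of (3) gives

$$|m-m'|=O\bigl(c(\rho/a+a\rho^4)\delta+c^2c^{-2.97}\Delta\bigr)=o(\Delta).$$

Next, $\mathbb EZZ'=e^{c\,\mathbb Ep_1p_1'}$ and $|s-s'|=O(\rho\delta)$. Hence

$$\|Z-Z'\|^2=(e^{cs/2}-e^{cs'/2})^2+2e^{c(s+s')/2}(1-e^{-c\delta^2/2})=O(c\delta^2).$$

Since $\rho\sqrt c=o(1)$, this gives $\|u-u'\|\le2|\lambda-\lambda'|+o(\Delta)$.

Finally, $0\le\partial_uf_\theta\le1$, $\;1-\partial_uf_\theta\le2u$ and $|\partial_\theta f_\theta|\le u^2$. From $\lambda-m=\mathbb E[u-f_\theta(u)]$ we obtain

$$|\lambda-\lambda'|\le|m-m'|+\|u+u'\|\,\|u-u'\|+|\theta-\theta'|\,\mathbb Eu'^2=o(\Delta).$$

The pair $(f_\theta(u),f_{\theta'}(u'))$ is a coupling of $\mu$ and $\mu'$, so

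$$\delta\le\|u-u'\|+|\theta-\theta'|\,\|u'^2\|=o(\Delta).$$

Thus $\Delta=o(\Delta)$. For large $c$ this means $\Delta=0$, so $\mu=\mu'$ and $a=a'$. ∎

**Completion of the proof.** Lemma 8 gives existence of a solution of (2)–(4), and Lemma 9 gives uniqueness. So $(a,\mu)$ is deterministic and does not depend on the subsequence, and $\Pi_N$ converges. The asymptotics of $a$ follow from (1). Part (i) is in Lemma 4.

For (ii), let $T=a^{U-j}$ be the mean number of points at levels $\ge j$. The mean number at level $j-i$ is $\theta a^iT$. Summing over the top level $j$ and averaging over $U$ gives

$$\frac1y\int_0^\infty e^{-a^rT}\prod_{i=0}^r\frac{(\theta a^iT)^{k_i}}{k_i!}\,\frac{dT}T,$$

which equals (5).

For (iii), a sampled vertex is uncovered in all minimum covers iff its coordinate is $1$ in all $K$ top marks. By (i), two sampled vertices can be covered together iff some top mark has both coordinates $0$. The fractions $q_+$ and $F$ are approximated in $L^2$, uniformly in $N$, by averages over the first $m$ sample vertices. In the limit, the $K$ top marks have conditionally independent Bernoulli($p_j$) coordinates. The law of large numbers gives the formulas for $q_+$ and $F$.

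For $q_-$, add $r=1$ or $r=2$ new vertices as in a recorded move. By (T), each is negatively frozen in a given top state with conditional probability $p_-$. These events are independent over states and new vertices, and independent of the levels. Hence

$$\mathbb E[q_-^r;K=k]\to(\mathbb Ep_-^k)^r\,\frac{\theta^k}{ky},\qquad r=1,2,$$

which gives the formula for $q_-$.

For (iv), let $\phi(n,t)$ be the mean independence number with $n$ vertices and edge probability $t$. Deleting a vertex lowers $\alpha$ iff it lies in all maximum independent sets. Adding an edge lowers $\alpha$ iff both its ends do. Therefore

$$\phi(n,t)-\phi(n-1,t)=\mathbb Eq_+,\qquad\partial_t\phi(n,t)=-\frac1{1-t}\,\mathbb E\binom{nq_+}2.$$

For $t$ between $c/(N+1)$ and $c/N$, the graphs on $N+1$ vertices are within $o(1)$ of each other in total variation. So

$$\phi\Bigl(N+1,\frac c{N+1}\Bigr)-\phi\Bigl(N,\frac cN\Bigr)=\mathbb Eq_++\frac c2\,\mathbb Eq_+^2+o(1).$$

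By (6) and (7), the right side converges to

$$-\frac1y\,\mathbb E\ln(1-\theta p)-\frac c{2y}\,\mathbb E\ln(1-\theta p\tilde p).$$

The Cesàro limit of the left side is $\rho$. Since $1-\theta p=1/(1+(a-1)P)$, this is (8). ∎
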